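\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\be}{\mathbf e}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vt}{\vartheta}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}{Hypothesis}

\begin{document}

\title[Rough heat systems]{Rough heat systems: global solutions, and explosion below the exponent $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rough paths theory; Convolutional integrals; Stochastic heat equation; Global existence; Fractional Brownian motion.}

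\begin{abstract}
We prove that systems of heat equations with a bounded smooth nonlinearity, driven by a rough signal of H\"older exponent $\ga\ge1/4$, have global solutions. No smallness, smoothing or comparison principle is needed. The exponent is sharp: we exhibit a system which explodes below it. For a real fractional Brownian motion, all such systems are globally solvable if and only if $H\ge 1/4$. For a multidimensional one, they are globally solvable for every $H>1/4$.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $x$ be an $\ell$-dimensional path with H\"older exponent $\ga>0$, and let $S_t=e^{tA}$ be a heat semigroup on the torus $\T^d=(\R/2\pi\mathbb Z)^d$. Consider the convolutional Volterra equation
\begin{equation}\label{eq:mild}
y_t=S_ty_0+\int_0^tS_{t-u}f(y_u)\,du+\int_0^tS_{t-u}\,\si(y_u)\,dx_u .
\end{equation}
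The unknown $y_t$ maps $\T^d$ to $\R^n$, and $f,\si$ act pointwise. Thus \eqref{eq:mild} is the mild form of the system
\begin{equation}\label{eq:main}
dy_t=\big(Ay_t+f(y_t)\big)\,dt+\si(y_t)\,dx_t .
\end{equation}
Suppose that $\si$ is bounded together with its derivatives, and that $f$ is Lipschitz. Solutions are then global if $x$ is smooth. They are also global for rough $x$ if $A$ is removed. This article determines when they are global in the presence of both a rough signal and a Laplacian.

\smallskip

Global existence is a central difficulty for rough convolution equations. For scalar kernels, the direct approach of Deya and Tindel \cite{DT1} gave only local solutions below the Young exponent $1/2$. In \cite{DT} they reached global solutions for $\ga>1/3$ by writing the kernel as a superposition of exponentials. Singular scalar kernels were treated later in \cite{PT,HT,BK}. The heat semigroup is also a superposition of exponentials, and the same convolutional calculus underlies the work of Gubinelli and Tindel \cite{GT} and of Deya, Gubinelli and Tindel \cite{DGT} on \eqref{eq:mild}. In the rough regime, however, \cite{DGT} gives local solutions for pointwise nonlinearities, and global ones after a smoothing of $\si$. The local theory was extended in \cite{GH,GHN}. The global theorem of Hesse and Neam\c tu \cite{HN} requires bounded derivatives of $\si$ as a map between function spaces. This suits linear or regularizing coefficients, but not general composition operators.

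For a single equation one can use the comparison principle, as in \cite{LS,DF}. The a priori bounds of \cite{CFW,SZZ} for the generalized parabolic Anderson model also concern a single equation and rely on the maximum principle. For systems, the results of \cite{LT} on the associated backward equations need smallness or a special structure. To our knowledge, global existence for general systems \eqref{eq:main} was open for every $\ga\le1/2$. This includes the existence of a global stochastic semiflow when $x$ is a Brownian motion.

\smallskip

We work in the following setting.

\smallskip\noindent
{\it (i)} The operator is $A=a\Delta$, where $a$ is a constant real $n\times n$ matrix whose eigenvalues have positive real parts. Unequal diffusivities and cross-diffusion are allowed.

\smallskip\noindent
{\it (ii)} The coefficients may depend on the space variable $\xi$. We assume that $\si\in C_b^\infty(\T^d\times\R^n;\R^{n\times\ell})$, and that $f$ is smooth with bounded derivatives of all positive orders. We write $\si(y)$ for $\xi\mapsto\si(\xi,y(\xi))$.

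\smallskip\noindent
{\it (iii)} The signal is a weakly geometric rough path. Solutions are defined in Section \ref{sec:local} for every $\ga>0$, and they are the limits of the classical solutions driven by smooth approximations of $x$. The H\"older--Besov spaces on $\T^d$ are denoted by $\cC^\kappa$.

\smallskip

Our main results are the following (see Theorems \ref{thm:global} and \ref{thm:explosion} for more precise statements).

\begin{theorem}\label{thm:A}
Let $0<\ga\le1/2$ and $1-\ga<\beta<1$.
\begin{enumerate}
\item If $\ga\ge1/4$, then for every weakly geometric $\ga$-H\"older rough path $x$ and every $y_0\in\cC^{2\beta}$, equation \eqref{eq:main} has a unique solution on $[0,\infty)$. On bounded time intervals it depends continuously on $(y_0,x)$.
\item There is a vector field $\si\in C_b^\infty(\R^8;\R^8)$ with the following property. For every $\ga<1/4$, there are a real $\ga$-H\"older path $x$ and a smooth $y_0$ for which the solution of $dy=\Delta y\,dt+\si(y)\,dx$ explodes no later than time $1$.
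\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:B}
Let $x$ be an $\ell$-dimensional fractional Brownian motion with Hurst parameter $H$, with its canonical lift.
\begin{enumerate}
\item Assume that $H>1/4$, or that $H=1/4$ and $\ell=1$. Let $1-\min(H,1/2)<\beta<1$. Then, almost surely, \eqref{eq:main} has a unique global solution for all $a,f,\si$ as above and all $y_0\in\cC^{2\beta}$.
\item Assume that $H<1/4$ and $\ell=1$. The system of Theorem \ref{thm:A}(2) has deterministic smooth initial conditions $y_0^L$, $L>0$, such that, almost surely, the solution explodes no later than time $1$ for all large $L$.
\end{enumerate}
\end{theorem}

The exponent $1/4$ is familiar as the point where the L\'evy area of fractional Brownian motion ceases to exist \cite{CQ}. The obstruction found here is of another kind. It occurs for a one-dimensional signal, which has no area, and it persists for every uniform approximation of that signal.

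\smallskip

The proofs rest on three ideas.

\smallskip\noindent
{\it (i)} We compare the increments of $y$ with the flow of the equation $dv=\si(v)\,dx$. This way of reading a rough equation comes from Davie \cite{Da} and Bailleul \cite{Ba}, and is related to the flow transformation of \cite{LS}. It makes the error in the sewing lemma \emph{linear} in the controlled remainder, however many iterated integrals $x$ requires.

\smallskip\noindent
{\it (ii)} We estimate the convolution one frequency block at a time. The blocks play the role of the Laplace variable of \cite{DT}. The outcome is that the noise acts as a drift of size $\|\nabla y\|_\infty^{2-4\ga}$, which is at most linear exactly when $\ga\ge1/4$.

\smallskip\noindent
{\it (iii)} Below $1/4$ we build a system in which this superlinear drift really occurs, and in which two groups of components amplify each other in turn. Growth is detected by testing against an eigenfunction, as in Kaplan's method \cite{Ka}. Designing a nonlinearity to run a cascade in stages is in the spirit of \cite{Ta}.

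\smallskip

Section \ref{sec:alg} collects the tools from algebraic integration and the convolution estimates. Section \ref{sec:local} contains the local theory. Global existence is proved in Section \ref{sec:global} and explosion in Section \ref{sec:explosion}. Section \ref{sec:fbm} applies both results to fractional Brownian motion.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Algebraic integration}\label{sec:alg}

This section fixes the notation and proves the linear estimates used later. We write $\|\cdot\|$ for the supremum norm on $\T^d$, and $U\lesssim V$ for $U\le CV$.

\subsection{Increments}
For a path $g$, a two-parameter function $\Xi$ and $s\le u\le t$, set
\[
(\delta g)_{ts}=g_t-g_s,\qquad (\delta\Xi)_{tus}=\Xi_{ts}-\Xi_{tu}-\Xi_{us},\qquad
[\Xi]_\mu=\sup_{s<t}\frac{\|\Xi_{ts}\|}{|t-s|^\mu}.
\]
We use the sewing lemma of \cite{Gu}; see also \cite[Section 2.1]{DT}. Let $\Xi$ be continuous, with $\|(\delta\Xi)_{tus}\|\le K|t-s|^\mu$ for some $\mu>1$. Then the Riemann sums of $\Xi$ converge to the increments of a path $I$, and $[\delta I-\Xi]_\mu\le c_\mu K$. Telescoping along the points $t^m_i=s+i2^{-m}(t-s)$ gives
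\begin{equation}\label{eq:dyadic}
(\delta I)_{ts}-\Xi_{ts}=-\sum_{m\ge0}\ \sum_{0\le i<2^m}(\delta\Xi)_{t^m_{i+1}\,t^{m+1}_{2i+1}\,t^m_i}.
\end{equation}

\subsection{The flow associated with the signal}

\begin{hypothesis}\label{hyp:1}
For some $\ga\in(0,1/2]$, the signal $x$ is a weakly geometric $\ga$-H\"older rough path on every bounded interval. An exponent $\beta\in(1-\ga,1)$ is fixed.
\end{hypothesis}

Let $v+\psi_{ts}(\xi,v)$ be the value at time $t$ of the solution of $dv=\si(\xi,v)\,dx$ started from $v$ at time $s$. Let $|\cdot|_k$ be the $C^k_b$ norm in $(\xi,v)$, and let $\rho_\ga$ be the inhomogeneous $\ga$-H\"older rough path distance. We need the following standard facts \cite[Chapters 8, 10 and 11]{FV}. The flow property reads
\begin{equation}\label{eq:flow}
\psi_{ts}(v)=\psi_{us}(v)+\psi_{tu}\big(v+\psi_{us}(v)\big).
\end{equation}
For all $k$ and $T$, and for two signals $x,x'$, we have on $[0,T]$
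\begin{equation}\label{eq:psi}
|\psi_{ts}|_k\le C|t-s|^\ga,\qquad |\psi_{ts}-\psi'_{ts}|_k\le C\rho_\ga(x,x')\,|t-s|^\ga,
\end{equation}
with $C$ uniform on bounded sets of rough paths. Finally, $x$ is a limit of lifts of smooth paths in $\rho_{\ga'}$ for every $\ga'<\ga$.

When $\ell=1$, every H\"older path has a canonical lift. The flow is then that of $\si$ at time $(\delta x)_{ts}$, so $|\psi_{ts}|_k\lesssim|(\delta x)_{ts}|$.

\subsection{Convolutional estimates}
Let $(P_j)_{j\ge0}$ be the Littlewood--Paley blocks, with $P_0$ containing the low frequencies. Set $\la_j=4^j$ and $\|g\|_\kappa=\sup_j2^{j\kappa}\|P_jg\|$. For non-integer $\kappa>0$ this is the H\"older norm of $\cC^\kappa$. We recall two facts from \cite[Chapter 2]{BCD}. First, for $t\le T$,
\begin{equation}\label{eq:heat}
\|S_tP_jg\|+\la_j^{-1}\|AS_tP_jg\|\le Ce^{-c\la_jt}\|P_jg\|.
\end{equation}
(The usual proof applies to the matrix symbol $e^{-ta|\cdot|^2}$.) Second, for $\kappa>0$ and $k$ large enough, composition $(\psi,g)\mapsto\psi(g)$ is linear in $\psi\in C^k_b$ and is bounded and Lipschitz in $g$ on bounded subsets of $\cC^\kappa$, with values in $\cC^\kappa$.

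\begin{lemma}\label{lem:linear}
Let $y:[0,\tau]\to C(\T^d;\R^n)$ be continuous, with $\tau\le T$. Assume that, in the sense of distributions,
\begin{equation}\label{eq:lin}
(\delta y)_{ts}=\int_s^tAy_u\,du+G_{ts}+J_{ts},
\end{equation}
and set $R=\delta y-G$. Then
\begin{equation}\label{eq:block}
\|P_jy_t\|\lesssim\|P_jy_0\|+\int_0^\infty\la_je^{-c\la_jh}\,\|P_j(G+J)_{t,(t-h)^+}\|\,dh .
\end{equation}
For every $r>0$,
\begin{equation}\label{eq:rem}
\|R_{ts}\|\lesssim\|J_{ts}\|+\sum_{\la_jr\le1}\la_j\int_s^t\|P_jy_u\|\,du
+\sum_{\la_jr>1}\big(\|P_jy_s\|+\|P_jy_t\|+\|P_jG_{ts}\|\big).
\end{equation}
In particular, let $\eta\in(\beta-\ga,\beta)$ and $\tau\le1$, and suppose that $\|G_{ts}\|_{2\eta}\le K|t-s|^\ga$ and $\|J_{ts}\|\le K|t-s|$. Then, with $\mu=\min(\ga+\eta-\beta,1-\beta)>0$,
\begin{equation}\label{eq:schauder}
\sup_{t\le\tau}\|y_t\|_{2\beta}+[R]_\beta\lesssim\|y_0\|_{2\beta}+K\tau^\mu .
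\end{equation}
\end{lemma}

\begin{proof}
We have $G+J=\delta I$, where $I_t=y_t-\int_0^tAy_u\,du$. Variation of constants and an integration by parts give
\[
P_jy_t=S_tP_jy_0+S_tP_j(\delta I)_{t0}-\int_0^tAS_{t-u}P_j(\delta I)_{tu}\,du .
\]
By \eqref{eq:heat} this yields \eqref{eq:block}; the middle term corresponds to $h>t$.

For \eqref{eq:rem}, write $R_{ts}=\int_s^tAy_u\,du+J_{ts}$ on the blocks with $\la_jr\le1$, and $R=\delta y-G$ on the others. The partial sums of the $P_j$ are uniformly bounded for $\|\cdot\|$, which takes care of $J$.

Under the last assumptions, the integral in \eqref{eq:block} is bounded by a multiple of
\[
K\la_j^{-\eta}\min(\la_j^{-1},\tau)^\ga+K\min(\la_j^{-1},\tau)\lesssim K\tau^\mu\la_j^{-\beta}.
\]
This bounds $\|y_t\|_{2\beta}$. Now take $r=t-s$ in \eqref{eq:rem}. Since $0<\eta<\beta<1$, the sums are geometric, and \eqref{eq:schauder} follows.
\end{proof}

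%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rough heat systems: local solutions}\label{sec:local}

Hypothesis \ref{hyp:1} is in force in this section and the next. We begin with a computation which is not used in the proofs, but which explains the threshold.

\subsection{Heuristic considerations}
Suppose that $y$ has a large slope $N$. Then $\si(y)$ oscillates in space with wavelength $N^{-1}$. The semigroup damps such oscillations in a time $N^{-2}$, so the noise maintains a fluctuation of size $N^{-2\ga}$ in $y$. This fluctuation is integrated against the noise a second time. Each time step of length $N^{-2}$ contributes $N^{-4\ga}$, and these contributions can have a common sign. At large scales we therefore expect
\[
\partial_ty=Ay+O\big(|\nabla y|^{2-4\ga}\big).
\]
For a single equation such a term is harmless, because it vanishes at a maximum point. For a system it can cause explosion as soon as $2-4\ga>1$.

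\subsection{Integration of controlled paths}

\begin{definition}
A continuous path $y:[0,\tau]\to C(\T^d;\R^n)$ is \emph{controlled by the flow} if
\[
\cN[y]:=\sup_{t\le\tau}\|y_t\|_{2\beta}+[R^y]_\beta<\infty,\qquad\text{where}\quad R^y_{ts}=(\delta y)_{ts}-\psi_{ts}(y_s).
\]
\end{definition}

For such a path put $\Xi_{ts}=\psi_{ts}(y_s)$. By \eqref{eq:flow},
\begin{equation}\label{eq:dXi}
(\delta\Xi)_{tus}=\psi_{tu}(y_u-R^y_{us})-\psi_{tu}(y_u),
\qquad\text{so}\qquad
\|(\delta\Xi)_{tus}\|\lesssim|\psi_{tu}|_1\,\|R^y_{us}\| .
\end{equation}
Since $\ga+\beta>1$, the sewing lemma applies. We denote the limit of the Riemann sums of $\Xi$ over $[s,t]$ by $\cJ_{ts}(\si(y)\,dx)$. If $x$ is smooth, then $\Xi_{ts}=\si(y_s)\dot x_s(t-s)+o(t-s)$, and we recover the ordinary integral.

\begin{definition}
A \emph{solution} of \eqref{eq:main} on $[0,\tau]$ is a path controlled by the flow such that, in the sense of distributions,
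\[
(\delta y)_{ts}=\int_s^t\big(Ay_u+f(y_u)\big)\,du+\cJ_{ts}(\si(y)\,dx).
\]
\end{definition}

Thus a solution satisfies \eqref{eq:lin} with $R=R^y$ and
\begin{equation}\label{eq:GJ}
G_{ts}=\psi_{ts}(y_s),\qquad J_{ts}=\cJ_{ts}(\si(y)\,dx)-\psi_{ts}(y_s)+\int_s^tf(y_u)\,du .
\end{equation}
Solutions on adjacent intervals can be concatenated, because $R^y_{ts}=R^y_{tu}+R^y_{us}-(\delta\Xi)_{tus}$.

\subsection{Existence, uniqueness and stability}

\begin{proposition}\label{prop:local}
For every $y_0\in\cC^{2\beta}$ there is a unique maximal solution, defined on an interval $[0,T^*)$. If $T^*<\infty$, then $\|y_t\|_{2\beta}\to\infty$ as $t\uparrow T^*$. If $T<T^*$ and $(y_0',x')$ is close enough to $(y_0,x)$, then the corresponding solution $y'$ exists on $[0,T]$, and
\[
\sup_{t\le T}\|y_t-y_t'\|_{2\beta}\lesssim\|y_0-y_0'\|_{2\beta}+\rho_\ga(x,x').
\]
\end{proposition}

\begin{proof}
Fix $\eta\in(\beta-\ga,\beta)$.

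\smallskip\noindent
{\it Step 1: a priori bound.} Let $y$ be a solution on $[0,\tau]$, with $\tau\le1$. By \eqref{eq:psi}, \eqref{eq:dXi} and the sewing lemma, \eqref{eq:schauder} applies with $K\lesssim Q(\sup_t\|y_t\|_{2\eta})+\cN[y]$, for some increasing function $Q$. For small $\tau$ we absorb $\cN[y]$ and get
\[
\cN[y]\le C\|y_0\|_{2\beta}+C\tau^\mu Q\big(\sup_{t\le\tau}\|y_t\|_{2\eta}\big).
\]
The map $t\mapsto\|y_t\|_{2\eta}$ is continuous by interpolation, and it is bounded by $\cN[y]$. A continuity argument gives $\cN[y]\le C\|y_0\|_{2\beta}+1$ whenever $\tau\le\tau_*$. Here $\tau_*>0$ depends only on bounds for $\|y_0\|_{2\beta}$ and for the rough path.

\smallskip\noindent
{\it Step 2: stability.} Let $y,y'$ be solutions driven by $x,x'$, and set
\[
D=\sup_{t\le\tau}\|y_t-y'_t\|_{2\beta}+[R^y-R^{y'}]_\beta .
\]
Constants in this step may depend on $\cN[y]$ and $\cN[y']$. Formula \eqref{eq:dXi} can be written
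\[
(\delta\Xi)_{tus}=-\int_0^1\nabla_v\psi_{tu}(y_u-qR^y_{us})\,R^y_{us}\,dq .
\]
Together with \eqref{eq:psi}, this gives $\|\delta(\Xi-\Xi')_{tus}\|\lesssim(D+\rho_\ga(x,x'))|t-s|^{\ga+\beta}$. The composition estimate gives $\|(G-G')_{ts}\|_{2\eta}\lesssim(D+\rho_\ga(x,x'))|t-s|^\ga$. Apply \eqref{eq:schauder} to $y-y'$:
\[
D\lesssim\|y_0-y_0'\|_{2\beta}+\tau^\mu\big(D+\rho_\ga(x,x')\big).
\]
For small $\tau$ we absorb $D$. This proves local stability and uniqueness.

\smallskip\noindent
{\it Step 3: existence.} Take $\ga'<\ga$ with $\ga'+\beta>1$, and smooth paths $x^k\to x$ in $\rho_{\ga'}$. The classical mild solutions $y^k$ are global, since the nonlinearity is Lipschitz. They are controlled by their flows, by \eqref{eq:schauder} with $G=0$. Steps 1 and 2, used with $\ga'$, show that $(y^k,R^{y^k})$ is a Cauchy sequence on an interval independent of $k$. The integrals converge by the estimate of Step 2, so the limit is a solution. The remaining assertions follow by iteration, because the length of the interval is controlled by $\|y_0\|_{2\beta}$.
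\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Global solutions}\label{sec:global}

A fractional Brownian motion with $H=1/4$ is not $1/4$-H\"older. To include it, we measure the flow in an integral norm, as in the Besov rough path theory of \cite{FS}. For fixed $T$, set
\[
\omega_r(t)=\sup\big\{|\psi_{vu}|_2:\ u\le v,\ \ u,v\in[0,T]\cap[t-r,t+r]\big\}.
\]

\begin{hypothesis}\label{hyp:2}
For all finite $T$ and $p$, we have $\sup_{r>0}r^{-1/4}\|\omega_r\|_{L^p(0,T)}<\infty$.
\end{hypothesis}

By \eqref{eq:psi}, $\omega_r(t)\lesssim r^\ga$. So Hypothesis \ref{hyp:2} holds when $\ga\ge1/4$, and the next theorem, with Proposition \ref{prop:local}, proves Theorem \ref{thm:A}(1).

\begin{theorem}\label{thm:global}
Under Hypotheses \ref{hyp:1} and \ref{hyp:2}, we have $T^*=\infty$ for every $y_0\in\cC^{2\beta}$. Moreover,
\[
\sup_{t\le T}\|y_t\|_{C^1}\le C_T\big(1+\|y_0\|_{2\beta}\big),
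\]
where $C_T$ does not depend on $y_0$.
\end{theorem}

\begin{proof}
Let $y$ be a solution on $[0,T']$, with $T'\le T$. No constant below depends on $y$ or on $T'$. Choose $\ep$, $\kappa$, $p$ and $\theta$ with
\[
0<\ep<\min(2\ga,\,2\beta-1,\,1/2),\qquad\kappa=1+\ep,\qquad\theta=1-2/p>\beta .
\]
With $G$ and $J$ as in \eqref{eq:GJ}, define the finite quantities
\[
N=1+\|y_0\|_{2\beta}+\sup_{t\le T'}\|y_t\|_\kappa,\qquad F=[J]_\theta .
\]
The main point is to prove that $F\lesssim N$.

\smallskip\noindent
{\it Step 1: the frequency blocks.} The chain rule gives $\|\psi(y_s)\|_\kappa\lesssim|\psi|_2N^\kappa$. Indeed, $\nabla\psi(y_s)$ has $\ep$-H\"older norm $\lesssim|\psi|_2N^\ep$, and $\nabla y_s$ has $\ep$-H\"older norm $\lesssim N$. Also $\|\psi(y_s)\|\le|\psi|_2$. Hence
\begin{equation}\label{eq:bj}
\|P_jG_{ts}\|\lesssim b_j\,|\psi_{ts}|_2,\qquad b_j=\min\big(1,(N2^{-j})^\kappa\big).
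\end{equation}
Note that $b_j\le(N2^{-j})^q$ for every $q\in[0,\kappa]$. From \eqref{eq:block} and $\theta>\beta$ we get
\begin{equation}\label{eq:yj}
\|P_jy_t\|\lesssim\la_j^{-\beta}(N+F)+b_j\int_0^\infty\la_je^{-c\la_jh}\,\omega_h(t)\,dh .
\end{equation}

\smallskip\noindent
{\it Step 2: the remainder.} Let $\varrho_r(t)$ be the supremum of $\|R^y_{vu}\|$ over $u\le v$ in $[0,T']\cap[t-r,t+r]$. For $u$ in this set, $\omega_h(u)\le\omega_{h+r}(t)$. Inserting \eqref{eq:bj} and \eqref{eq:yj} in \eqref{eq:rem}, we find for $r\le1$
\[
\varrho_r(t)\lesssim r^\beta(N+F)+\sum_j\min(1,\la_jr)\,b_j\int_0^\infty\la_je^{-c\la_jh}\,\omega_{h+r}(t)\,dh .
\]
By Minkowski's inequality and Hypothesis \ref{hyp:2}, the last integral has $L^p$ norm $\lesssim(\la_j^{-1}+r)^{1/4}$. For $q=1\pm\ep$, which lies in $(0,3/2)$, we have
\[
\sum_{\la_jr\le1}r\la_j^{3/4}(N2^{-j})^q+\sum_{\la_jr>1}r^{1/4}(N2^{-j})^q\lesssim r^{1/4}(Nr^{1/2})^q .
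\]
Consequently,
\begin{equation}\label{eq:rho}
\|\varrho_r\|_{L^p(0,T')}\lesssim r^\beta(N+F)+r^{1/4}\min_\pm\,(Nr^{1/2})^{1\pm\ep}.
\end{equation}
For all $r$ we also have the trivial bound $\varrho_r\lesssim N$.

\smallskip\noindent
{\it Step 3: the effective drift.} Consider an interval of length $r=2^{-m}(t-s)$ in \eqref{eq:dyadic}. By \eqref{eq:dXi}, its contribution is $\lesssim\omega_r(u)\varrho_r(u)$ for every point $u$ of that interval. The sum over $i$ is therefore $\lesssim r^{-1}\int_s^t\omega_r\varrho_r$. H\"older's inequality and the linear growth of $f$ give
\[
\|J_{ts}\|\lesssim|t-s|^\theta\Big(N+\sum_rr^{-1}\|\omega_r\|_{L^p}\|\varrho_r\|_{L^p}\Big),
\]
where $r$ runs over the numbers $2^{-m}(t-s)$, $m\ge0$.

Fix $r_0\le1$. The terms with $r>r_0$ add up to at most $CN/r_0$. For $r\le r_0$ we use \eqref{eq:rho}. We multiply its first term by the bound $\|\omega_r\|_{L^p}\lesssim r^\ga$ and its second term by the bound $\|\omega_r\|_{L^p}\lesssim r^{1/4}$. These terms add up to at most a multiple of
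\[
r_0^{\ga+\beta-1}(N+F)+N\sum_r\min_\pm\,(Nr^{1/2})^{\pm\ep}.
\]
The last sum consists of two geometric series, and is bounded uniformly in $N$. Choosing $r_0$ small enough to absorb $F$, we obtain
\begin{equation}\label{eq:FN}
F\lesssim N .
\end{equation}

\smallskip\noindent
{\it Step 4: conclusion.} Return to \eqref{eq:yj}, and use \eqref{eq:FN}, $b_j\le N2^{-j}$ and $\omega_h\lesssim h^\ga$:
\[
\|P_jy_t\|\lesssim N\big(2^{-2\beta j}+2^{-(1+2\ga)j}\big).
\]
Both $2\beta$ and $1+2\ga$ exceed $\kappa$. Thus the blocks above a fixed index contribute at most $N/2$ to $\|y_t\|_\kappa$. The other blocks are controlled by $U(T'):=\sup_{t\le T'}\|y_t\|$, and so
\begin{equation}\label{eq:NU}
N\lesssim1+\|y_0\|_{2\beta}+U(T').
\end{equation}
Next, apply \eqref{eq:rem} with $r=t-s$, bounding $\|P_jy\|$ and $\|P_jG\|$ by $CN2^{-j}$. This gives $\|R^y_{ts}\|\lesssim N|t-s|^{1/2}$, and hence $\|(\delta y)_{ts}\|\lesssim N|t-s|^\ga$. With \eqref{eq:NU} we get, for all $h>0$,
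\[
U(T')\le U\big((T'-h)^+\big)+Ch^\ga\big(1+\|y_0\|_{2\beta}+U(T')\big).
\]
Fix $h$ with $Ch^\ga\le1/2$. The inequality holds for every $T'$ in the interval of existence, so we may iterate it at most $T/h+1$ times. We obtain $U(T')\lesssim1+\|y_0\|_{2\beta}$, and by \eqref{eq:NU} the same bound holds for $N$ and $F$.

Finally, suppose that $y$ is bounded in $\cC^{\kappa'}$. Then $\|G_{ts}\|_{\kappa'}\lesssim|t-s|^\ga$, and \eqref{eq:block} bounds $y$ in $\cC^{\min(\kappa'+2\ga,\,2\beta)}$. Starting from $\kappa'=\kappa$, finitely many such steps bound $\sup_{t\le T'}\|y_t\|_{2\beta}$ independently of $T'$. By Proposition \ref{prop:local}, $T^*>T$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Explosion below the exponent $1/4$}\label{sec:explosion}

In this section $\ell=1$, $A=\Delta$ and $f=0$. We take $d=1$ and write $\partial=\partial_\xi$. The case $d>1$ follows by considering functions of the first coordinate. The signal must now be rough from below.

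\begin{hypothesis}\label{hyp:3}
The real path $x$ is $\ga$-H\"older for some $\ga\in(0,1/2]$. There are $\alpha\in(0,1/4)$ and $\tau_0>0$ such that
\[
\int_I|x_{s+\tau}-x_s|\,ds\ge|I|\,\tau^\alpha
\]
for every $\tau\le\tau_0$ of the form $2^{-m}$ and every interval $I\subset[0,1]$ with $|I|\ge\tau^{1/4}$.
\end{hypothesis}

\subsection{The system}
The unknown is $y=(z,\theta^0,\theta^1,w)\in(\R^2)^4$, with $\theta^i=(\theta^{i,1},\theta^{i,2})$. The component $z$ records time and position. The components $\theta^0,\theta^1$ will become large, and $w$ transfers growth from one to the other.

Let $t_n=1-2^{-n}$, and call $[t_n,t_{n+1}]$ the $n$-th \emph{stage}. For $l=1,2$, choose smooth functions $\chi_{0,l}$ with values in $[0,1]$ and disjoint compact supports in $(0,1/2)$, such that $\chi_{0,l}=1$ on a closed interval $I_{0,l}$ of length $1/16$. Let $\chi_{n,l}$ and $I_{n,l}$ be their images under the increasing affine map from stage $0$ onto stage $n$. For $i=0,1$, set
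\[
g_{i,l}(t)=\sum_{n\equiv i\ (\mathrm{mod}\ 2)}2^{-n^2}\chi_{n,l}(t).
\]
These functions are smooth on $\R$, because $2^{-n^2}$ decays faster than any power of $2^{-n}$.

Let $\zeta\in C_c^\infty(\R^2)$ be equal to $1$ on $\{|w|\le2\}$. For $\vt\in\R$ and $w\in\R^2$, define
\[
b(\vt,w)=\cos\vt\;b_1(w)+\sin\vt\;b_2(w),\quad
b_1=\zeta(w)(1-|w|^2,\,0),\quad b_2=\zeta(w)(-w_2,\,w_1),
\]
and put $B_i=\sum_{l=1,2}g_{i,l}(-\log|z|)\,b(\theta^{i,l},w)$. Our system is
\begin{equation}\label{eq:system}
\begin{cases}
dz=\partial^2z\,dt,\\
dw=\partial^2w\,dt+(B_0+B_1)\,dx,\\
d\theta^i=\partial^2\theta^i\,dt+z\,\langle w,B_{1-i}\rangle\,dx,\qquad i=0,1.
\end{cases}
\end{equation}
The $B_i$ vanish unless $e^{-1}\le|z|\le1$ and $w\in\operatorname{supp}\zeta$. So \eqref{eq:system} has the form $dy=\partial^2y\,dt+\si(y)\,dx$ with $\si\in C_b^\infty(\R^8;\R^8)$. With $\be(\xi)=(\cos\xi,\sin\xi)$, the initial condition is
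\[
y_0^L=(\be,\ L\be,\ 0,\ 0).
\]

\begin{theorem}\label{thm:explosion}
Under Hypothesis \ref{hyp:3}, there is $L_0<\infty$ such that the following holds for all $L\ge L_0$. Let $x^k$ be any smooth paths converging uniformly to $x$ on $[0,1]$, and let $y^k$ be the classical solutions of \eqref{eq:system} driven by $x^k$ and started at $y_0^L$. Then
\[
\lim_{k\to\infty}\ \sup_{t\le1}\|y^k_t\|=\infty .
\]
In particular, the solution driven by $x$ has lifetime $T^*\le1$.
\end{theorem}

In the next two subsections, $y$ is the classical solution driven by a smooth path, denoted by $\bar x$.

\subsection{An energy identity}
We have $z_t=e^{-t}\be$, so $-\log|z_t|=t$. The function $q=1-|w|^2$ satisfies
\[
(\partial_t-\partial^2)q=2|\partial w|^2-2\langle w,B_0+B_1\rangle\,\dot{\bar x}.
\]
The last term is $q$ times a bounded function. By the maximum principle, $|w|\le1$. Set
\[
E_t=\|\partial w_t\|_{L^2},\qquad a_i(t)=e^t\int_\T\langle\theta^i_t,\be\rangle\,d\xi .
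\]

\begin{lemma}\label{lem:energy}
Let $i\equiv n$ modulo $2$. During stage $n$, $\theta^i$ solves the free heat equation and $a_i$ is constant. Moreover,
\[
a_{1-i}(t_{n+1})\ge a_{1-i}(t_n)+\int_{t_n}^{t_{n+1}}E_t^2\,dt-\pi .
\]
\end{lemma}

\begin{proof}
During this stage $B_{1-i}=0$, which gives the first assertion. Since $\partial^2\be=-\be$ and $e^t\langle z_t,\be\rangle=1$, we have
\[
a_{1-i}'(t)=\int_\T\langle w,B_i\rangle\,d\xi\ \dot{\bar x}_t=\frac12\frac d{dt}\|w_t\|_{L^2}^2+E_t^2 .
\]
Integrate this identity and use $0\le\|w\|_{L^2}^2\le2\pi$.
\end{proof}

\subsection{A lower bound on the dissipation}
The next lemma says that if the phase $\vt$ has a large gradient, each increment of the signal forces $w$ to have a gradient too.

\begin{lemma}\label{lem:increment}
Let $[s,t]\subset I_{n,l}$, let $i\equiv n$, and put $\vt=\theta^{i,l}$ and $h=2^{-n^2}(\bar x_t-\bar x_s)$. Assume that, on $[s,t]$,
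\[
|\bar x_t-\bar x_u|\le1,\qquad \|\partial\vt_u\|+\|\partial^2\vt_u\|\le N,
\]
where $N\ge1$. Then, with a universal constant,
\begin{equation}\label{eq:incr}
|h|\,\|\partial\vt_s\|_{L^2}^2\lesssim h^2N^2+N(1+E_s+E_t)+N^2\int_s^t\big(N+NE_u+E_u^2+E_s^2\big)\,du .
\end{equation}
\end{lemma}

\begin{proof}
On $[s,t]$ we have $\partial_uw=\partial^2w+2^{-n^2}b(\vt,w)\,\dot{\bar x}$ and $\partial_u\vt=\partial^2\vt$. Let $\Phi(r,\vt,\cdot)$ be the flow of the vector field $b(\vt,\cdot)$ at time $r$, and set
\[
v_u=\Phi\big(2^{-n^2}(\bar x_t-\bar x_u),\,\vt_u,\,w_u\big).
\]
Since $\partial_r\Phi=D_w\Phi\,b$, the terms containing $\dot{\bar x}$ cancel, and
\begin{equation}\label{eq:v}
\partial_uv=D_w\Phi\,\partial^2w+\partial_\vt\Phi\,\partial^2\vt,\qquad v_t=w_t,\qquad v_s=w_s+h\,b(\vt_s,w_s)+O(h^2).
\end{equation}
We test against $\Gamma=b(\vt_s,w_s)(\partial\vt_s)^2$, which satisfies $|\Gamma|\lesssim N^2$ and $|\partial\Gamma|\lesssim N^2(N+|\partial w_s|)$. This gives
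\begin{equation}\label{eq:three}
h\int_\T|b(\vt_s,w_s)|^2(\partial\vt_s)^2=\int_\T\langle w_t-w_s,\Gamma\rangle-\int_\T\langle v_t-v_s,\Gamma\rangle+O(h^2N^2).
\end{equation}
We estimate the three integrals in turn. For any smooth function $V$, the chain rule gives
\begin{equation}\label{eq:ibp}
\partial_\vt V(\vt_s,w_s)\,\partial\vt_s=\partial\big[V(\vt_s,w_s)\big]-D_wV(\vt_s,w_s)\,\partial w_s .
\end{equation}

First, $|b|^2=\frac12(|b_1|^2+|b_2|^2)+\partial_\vt V$ for a trigonometric polynomial $V$ in $\vt$. On the unit disc, $|b_1|^2+|b_2|^2=(1-|w|^2)^2+|w|^2\ge3/4$. By \eqref{eq:ibp} and an integration by parts, the integral on the left of \eqref{eq:three} is at least
\[
\tfrac38\|\partial\vt_s\|_{L^2}^2-CN(1+E_s).
\]

Second, $b=\partial_\vt V$ with $V=-\partial_\vt b$. The same integration by parts, with $|w_t-w_s|\le2$, gives
\[
\Big|\int_\T\langle w_t-w_s,\Gamma\rangle\Big|\lesssim N(1+E_s+E_t).
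\]

Third, we use \eqref{eq:v} and move one derivative off $\partial^2w$. Since $|\partial(D_w\Phi)|\lesssim N+|\partial w_u|$, we find
\[
\Big|\int_\T\langle\partial_uv,\Gamma\rangle\Big|\lesssim N^2E_u(N+E_u+E_s)+N^3 .
\]
Integrate this over $u\in[s,t]$. Combining the three estimates with $|h|\le1$ proves \eqref{eq:incr}.
\end{proof}

\subsection{The cascade}

\begin{proof}[Proof of Theorem \ref{thm:explosion}]
Set
\[
\nu=1-4\alpha,\qquad\ep=\frac{\min(\ga,\nu)}{100},\qquad L_n=L^{(1+\nu/8)^n}.
\]
Below, ``$L$ large'' and all implicit constants depend only on $\ga$, $\alpha$, $\tau_0$ and the H\"older norm of $x$. They do not depend on $n$ or on the approximations.

Suppose that $\sup_{t\le1}\|y^k_t\|\le K$ along a subsequence. Then $|a_i|\le2\pi eK$. Fix $n_*$ with $L_{n_*}>2\pi eK$. Take $\bar x=x^k$ for a large $k$ in the subsequence, chosen in Step 2. We shall prove by induction that, for $n\le n_*$ and $i\equiv n$,
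\begin{equation}\label{eq:ind}
a_i(t_n)\ge L_n,\qquad a_{1-i}(t_n)\ge0 .
\end{equation}
For $n=n_*$ this is a contradiction. The case $n=0$ is clear. Assume \eqref{eq:ind} for some $n<n_*$.

\smallskip\noindent
{\it Step 1: an interval on which the norms of the phase are comparable.} During stage $n$, the quantities $e^t\int\theta^{i,1}\cos\xi\,d\xi$ and $e^t\int\theta^{i,2}\sin\xi\,d\xi$ are constant, and their sum is at least $L_n$. Hence, for some $l$, the function $\vt=\theta^{i,l}$ satisfies $\|\partial\vt_t\|_{L^2}\ge L_n/10$ throughout the stage. This norm is nonincreasing in $t$.

Let $s_0$ be the right endpoint of $I_{n,l}$. Define recursively
\[
M_m=\|\partial\vt_{s_m}\|_{L^2},\qquad s_{m+1}=s_m-2M_m^{-\ep},
\]
and stop at the first $m$ for which $M_{m+1}\le M_m^{1+\ep}$. Until then $M_m\ge M_0^{(1+\ep)^m}$. For $L$ large we have, for every $n$,
\[
\sum_{m\ge0}2M_0^{-\ep(1+\ep)^m}\le4M_0^{-\ep}\le2^{-n-4}=|I_{n,l}|,\qquad M_0^{-\ep}\le2^{-n^2},
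\]
because $\log L_n$ grows exponentially in $n$. So all the $s_m$ lie in $I_{n,l}$. The procedure stops, since $\partial\vt$ is bounded on that interval.

At the stopping index put $M=M_m$ and $I=[s_m-M^{-\ep},s_m]$. Every point of $I$ is at distance at least $M^{-\ep}$ from $s_{m+1}$. The heat semigroup on $\T$ maps $L^2$ to $C^1$ with norm $\lesssim t^{-3/4}$ for $t\le1$. For $L$ large we deduce that, on $I$,
\begin{equation}\label{eq:MN}
\|\partial\vt\|_{L^2}\ge M\ge L_n/10,\qquad\|\partial\vt\|+\|\partial^2\vt\|\le N:=M^{1+2\ep}.
\end{equation}

\smallskip\noindent
{\it Step 2: choice of the time scale.} Let $\tau$ be the power of $2$ in $[M^{-2},2M^{-2})$. For $L$ large, $\tau\le\tau_0$ and $\tau^{1/4}\le|I|/2$. Heat smoothing from time $t_n$ gives $M\lesssim2^{n/2}K$. Thus $\tau\ge\tau_1$, for some $\tau_1>0$ which depends on $K$ and $n_*$ but not on $k$. We fix $k$ so that
\[
4\sup_{[0,1]}|x^k-x|\le\min(\tau_1^\alpha,\tau_1^\ga).
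\]
Let $I'$ be the set of $s$ such that $[s,s+\tau]\subset I$. Then $|I'|\ge|I|/2$, and Hypothesis \ref{hyp:3} gives
\begin{equation}\label{eq:xbar}
\frac1{|I'|}\int_{I'}|\bar x_{s+\tau}-\bar x_s|\,ds\ge\frac12M^{-2\alpha},\qquad
\sup_{|u-v|\le\tau}|\bar x_u-\bar x_v|\lesssim M^{-2\ga}.
\end{equation}

\smallskip\noindent
{\it Step 3: amplification.} For $s\in I'$, apply Lemma \ref{lem:increment} on $[s,s+\tau]$. We have $h^2N^2\lesssim M^{4\ep-2\ga}\,|h|M^2$, so this term is absorbed by the left side of \eqref{eq:incr} when $L$ is large. Since $\tau N^3\lesssim M^{1+6\ep}$ and $\tau N^2\lesssim M^{4\ep}$, what remains is
\[
|h|M^2\lesssim M^{6\ep}\Big(M(1+E_s+E_{s+\tau})+E_s^2+\frac1\tau\int_s^{s+\tau}(ME_u+E_u^2)\,du\Big).
\]
Average over $s\in I'$, and put $Y^2=|I|^{-1}\int_IE_u^2\,du$. By \eqref{eq:xbar}, $2^{-n^2}\ge M^{-\ep}$ and the Cauchy--Schwarz inequality,
\[
M^{3/2+\nu/2-7\ep}=M^{2-2\alpha-7\ep}\lesssim M(1+Y)+Y^2 .
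\]
If $Y\le M^{1/2+\nu/4}$, the right side is $\lesssim M^{3/2+\nu/4}$. This is impossible for $L$ large, since $7\ep<\nu/4$. Therefore
\[
\int_IE_u^2\,du\ge M^{1+\nu/2-\ep}\ge(L_n/10)^{1+\nu/4}\ge L_{n+1}+\pi
\]
for $L$ large. Lemma \ref{lem:energy} now gives \eqref{eq:ind} for $n+1$. This proves the divergence of the $y^k$.

\smallskip

If $T^*>1$, take for $x^k$ mollifications of $x$. They converge in $\rho_{\ga'}$ for every $\ga'<\ga$. By Proposition \ref{prop:local}, applied with $\ga'>1-\beta$, the $y^k$ would converge uniformly on $[0,1]$. Hence $T^*\le1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Application to fractional Brownian motion}\label{sec:fbm}

It remains to check our hypotheses on fractional Brownian paths. The first part of the next lemma is a form of their known Besov regularity \cite{CKR}. We include the short proof.

\begin{lemma}\label{lem:fbm}
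Let $x$ be a real fractional Brownian motion.
\begin{enumerate}
\item If $H=1/4$, then almost surely Hypothesis \ref{hyp:2} holds for every $\si$.
\item If $H<1/4$, then almost surely Hypothesis \ref{hyp:3} holds, for any $\ga<H$ and any $\alpha\in(H,1/4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\tau=2^{-m}$, let $Z_s=\tau^{-H}(x_{s+\tau}-x_s)$. These variables are standard Gaussian, and
\[
|\mathbb E[Z_sZ_t]|\lesssim(1+|t-s|/\tau)^{2H-2},\qquad\text{with}\quad2H-2<-1 .
\]
Gebelein's inequality \cite{Ge} states that $|\operatorname{Cov}(V(Z_s),V(Z_t))|\le|\mathbb E[Z_sZ_t]|\operatorname{Var}V(Z_s)$ for every square integrable $V$.

\smallskip\noindent
(1) It suffices to consider integers $T\ge 1$ and $p>4$. The variable $\tau\sum_{0\le i<T/\tau}|Z_{i\tau}|^p$ has constant mean and variance $\lesssim\tau$. By the Borel--Cantelli lemma it is almost surely bounded in $m$. In other words, the increments of $x$ over the dyadic intervals of generation $m$ have $\ell^p$ norm $\lesssim2^{m(1/p-1/4)}$.

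The oscillation of $x$ on a dyadic interval is at most a constant times the sum, over that generation and the finer ones, of the largest dyadic increment inside the interval. As $p>4$, the oscillations on the intervals of generation $m$ also have $\ell^p$ norm $\lesssim2^{m(1/p-1/4)}$. Finally, $\omega_r(t)$ is bounded by a constant times the oscillation of $x$ on $[0,T]\cap[t-r,t+r]$. Taking $2^{-m}$ comparable to $r$ gives $\|\omega_r\|_{L^p}\lesssim r^{1/4}$.

\smallskip\noindent
(2) Divide $[0,1]$ into dyadic cells of length $\la\in(\tau^{1/4}/8,\tau^{1/4}/4]$. The average of $|Z|$ over one cell has mean $\sqrt{2/\pi}>1/2$ and variance $\lesssim\tau/\la$. The probability that some cell has average below $1/2$ is therefore $\lesssim\tau/\la^2\lesssim\tau^{1/2}$. This is summable in $m$, so almost surely all the averages are at least $1/2$ for large $m$. If $|I|\ge\tau^{1/4}$, the cells contained in $I$ cover at least half of it. Hence
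\[
\int_I|x_{s+\tau}-x_s|\,ds\ge\tfrac14|I|\,\tau^H\ge|I|\,\tau^\alpha
\]
for small $\tau$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:B} and \ref{thm:A}(2)]
For $H>1/4$, the canonical lift is almost surely a geometric $\ga$-H\"older rough path for every $\ga<H$; see \cite{CQ} and \cite[Chapter 15]{FV}. Choose $\ga\in[1/4,1/2]$ with $1-\beta<\ga<H$, and apply Theorem \ref{thm:global}. For $H=1/4$ and $\ell=1$, choose $\ga\in(1-\beta,1/4)$, and combine Theorem \ref{thm:global} with Lemma \ref{lem:fbm}(1). In both cases the exceptional null set depends only on the signal, and not on the coefficients or the initial condition.

For $H<1/4$, combine Theorem \ref{thm:explosion} with Lemma \ref{lem:fbm}(2). Given $\ga<1/4$, a typical path with $H\in(\ga,1/4)$ provides the signal in Theorem \ref{thm:A}(2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin: \emph{Fourier analysis and nonlinear partial differential equations}. Springer (2011).

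\bibitem{Ba} I. Bailleul: Flows driven by rough paths. \emph{Rev. Mat. Iberoam.} 31 (2015).

\bibitem{BK} Y. Bruned, F. Katsetsiadis: Ramification of Volterra-type rough paths. arXiv:2105.03423.

\bibitem{CFW} A. Chandra, G. de Lima Feltes, H. Weber: A priori bounds for 2-d generalised parabolic Anderson model. Preprint (2024).

\bibitem{CKR} Z. Ciesielski, G. Kerkyacharian, B. Roynette: Quelques espaces fonctionnels associ\'es \`a des processus gaussiens. \emph{Studia Math.} 107 (1993).

\bibitem{CQ} L. Coutin, Z. Qian: Stochastic analysis, rough path analysis and fractional Brownian motions. \emph{Probab. Theory Related Fields} 122 (2002).

\bibitem{Da} A. M. Davie: Differential equations driven by rough paths: an approach via discrete approximation. \emph{Appl. Math. Res. Express} (2008).

\bibitem{DGT} A. Deya, M. Gubinelli, S. Tindel: Non-linear rough heat equations. \emph{Probab. Theory Related Fields} 153 (2012).

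\bibitem{DT1} A. Deya, S. Tindel: Rough Volterra equations 1: the algebraic integration setting. arXiv:0809.2000.

\bibitem{DT} A. Deya, S. Tindel: Rough Volterra equations 2: convolutional generalized integrals. arXiv:0810.1824.

\bibitem{DF} J. Diehl, P. Friz: Backward stochastic differential equations with rough drivers. \emph{Ann. Probab.} 40 (2012).

\bibitem{FS} P. Friz, B. Seeger: Besov rough path analysis. \emph{J. Differential Equations} 339 (2022).

\bibitem{FV} P. Friz, N. Victoir: \emph{Multidimensional stochastic processes as rough paths}. Cambridge University Press (2010).

\bibitem{Ge} H. Gebelein: Das statistische Problem der Korrelation als Variations- und Eigenwertproblem und sein Zusammenhang mit der Ausgleichsrechnung. \emph{Z. Angew. Math. Mech.} 21 (1941).

\bibitem{GH} A. Gerasimovi\v cs, M. Hairer: H\"ormander's theorem for semilinear SPDEs. \emph{Electron. J. Probab.} 24 (2019).

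\bibitem{GHN} A. Gerasimovi\v cs, A. Hocquet, T. Nilssen: Non-autonomous rough semilinear PDEs and the multiplicative sewing lemma. \emph{J. Funct. Anal.} 281 (2021).

\bibitem{Gu} M. Gubinelli: Controlling rough paths. \emph{J. Funct. Anal.} 216 (2004).

\bibitem{GT} M. Gubinelli, S. Tindel: Rough evolution equations. \emph{Ann. Probab.} 38 (2010).

\bibitem{HT} F. Harang, S. Tindel: Volterra equations driven by rough signals. arXiv:1912.02064.

\bibitem{HN} R. Hesse, A. Neam\c tu: Global solutions for semilinear rough partial differential equations. \emph{Stoch. Dyn.} 22 (2022).

\bibitem{Ka} S. Kaplan: On the growth of solutions of quasi-linear parabolic equations. \emph{Comm. Pure Appl. Math.} 16 (1963).

\bibitem{LT} J. Liang, S. Tang: Multidimensional backward stochastic differential equations with rough drifts. Preprint (2023).

\bibitem{LS} P.-L. Lions, P. Souganidis: Fully nonlinear stochastic pde with semilinear stochastic dependence. \emph{C. R. Acad. Sci. Paris} 331 (2000).

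\bibitem{PT} D. Pr\"omel, M. Trabs: Paracontrolled distribution approach to stochastic Volterra equations. arXiv:1812.05456.

\bibitem{SZZ} H. Shen, R. Zhu, X. Zhu: Global well-posedness for 2D generalized parabolic Anderson model via paracontrolled calculus. Preprint (2024).

\bibitem{Ta} T. Tao: Finite time blowup for an averaged three-dimensional Navier--Stokes equation. \emph{J. Amer. Math. Soc.} 29 (2016).

\end{thebibliography}

\end{document}
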